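\documentclass[11pt]{amsproc}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,booktabs}
\usepackage[margin=1.15in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{notation}[thm]{Notation}
\newtheorem{remark}[thm]{Remark}
\newtheorem{de}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{result}[thm]{Result}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title[Nonnegative sums and their antidesigns]{Nonnegative sums and their antidesigns: the Manickam-Mikl\'os-Singhi conjecture for large $k$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $x_1,\dots,x_n$ be real numbers with a nonnegative sum. Manickam, Mikl\'os and Singhi conjectured in 1988 that for $n\ge 4k$ at least $\binom{n-1}{k-1}$ of the $k$-subsets of these numbers have a nonnegative sum. This was known for $n\ge\min\{8k^2,10^{46}k\}$. After centering, the sums form an eigenvector for the smallest eigenvalue of the Kneser graph. We use the language of antidesigns and of heavy and light objects, which Heering, Lansdown and Metsch developed for Erd\H{o}s-Ko-Rado sets of chambers, and prove the conjecture for all $k\ge 10^5$, together with the case of equality. We also prove it for every $k$ when $n\ge 5k$. Thus only finitely many pairs $(n,k)$ remain undecided.
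\end{abstract}

\maketitle

\section{Introduction}

The theorem of Erd\H{o}s, Ko and Rado \cite{EKR} says that for $n>2k$ the largest intersecting families of $k$-subsets of an $n$-set consist of the $\binom{n-1}{k-1}$ subsets through one element. The same families are expected to be extremal in a minimization problem, which originates in the study of distribution invariants of association schemes \cite{BM,MS}: \textit{If $n$ real numbers have a nonnegative sum, how few of their $k$-subsets can have a nonnegative sum? For which numbers does this happen?}

More formally, let $x_1,\dots,x_n$ be real numbers with $x_1+\dots+x_n\ge 0$, which we call \emph{weights}. The weight of a subset $S$ of $[n]:=\{1,\dots,n\}$ is $x(S):=\sum_{i\in S}x_i$, and $S$ is \emph{nonnegative} or \emph{negative} according to the sign of $x(S)$. The following example has few nonnegative $k$-sets.

\begin{example}\label{ex:classical}
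Give one element the weight $n-1$ and all others the weight $-1$. The nonnegative $k$-sets are the $\binom{n-1}{k-1}$ sets that contain this element. We call a family of this form \emph{classical}.
\end{example}

Manickam and Mikl\'os \cite{MM} and Manickam and Singhi \cite{MS} conjectured that for $n\ge 4k$ there are always at least $\binom{n-1}{k-1}$ nonnegative $k$-sets. The factor $4$ cannot be replaced by $3$. For $n=3k+1$ and $k\ge 3$, three weights $2-3k$ and $3k-2$ weights $3$ give only $\binom{3k-2}{k}<\binom{n-1}{k-1}$ nonnegative $k$-sets.

The conjecture holds when $k$ divides $n$ \cite{BM,MS}, and Hartke and Stolee \cite{HS} verified it by computer for $k\le 7$. For general $k$ the first results required $n$ to be superexponential in $k$, see \cite{BM,MM,Tyomkyn}. Alon, Huang and Sudakov \cite{AHS} obtained the polynomial range $n\ge 33k^2$, which Chowdhury, Sarkis and Shahriari \cite{CSS} extended to $n\ge 8k^2$. Pokrovskiy \cite{Pokrovskiy} proved the following linear bound. These are the strongest established results that we know of.\footnote{A proof of the whole conjecture was announced in \cite{Blinovsky}. To our knowledge it has not been confirmed, and we make no use of it.}

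\begin{thm}[\cite{Pokrovskiy}]
If $n\ge 10^{46}k$, then there are at least $\binom{n-1}{k-1}$ nonnegative $k$-sets.
\end{thm}

Our approach takes its terminology from, and in part parallels, the classification of maximum Erd\H{o}s-Ko-Rado sets of chambers by Heering, Lansdown and Metsch \cite{HLM}. They use \emph{antidesigns}, which are weightings orthogonal to the eigenspace for the smallest eigenvalue of a Kneser graph. An antidesign based on a subspace shows that the subspace is either \emph{heavy}, meaning that all chambers through it lie in the family, or that many members of the family are opposite to it. A counting argument then shows that heavy subspaces must occur.

In our problem it is the function $S\mapsto x(S)$, and not the characteristic vector of the family, that lies in this eigenspace once the weights are centered. This was already exploited in \cite{CSS}. We give three families of antidesigns in Section \ref{sec:antidesigns}. In Section \ref{sec:classification} we show that, if there are few nonnegative sets, then more than half of the sets through the element of largest weight are nonnegative. If this element is light, then the sets opposite to its negative sets supply too many further nonnegative sets. This leads to the conjectured range.

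\begin{thm}\label{thm:main}
Let $k\ge 10^5$ and $n\ge 4k$. For any $n$ real numbers with a nonnegative sum there are at least $\binom{n-1}{k-1}$ nonnegative $k$-sets. If equality holds, then these sets form a classical family.
\end{thm}

The same argument with other parameters covers all $k$ in a slightly smaller range.

\begin{thm}\label{thm:five}
Let $k\ge 1$ and $n\ge 5k$. For any $n$ real numbers with a nonnegative sum there are at least $\binom{n-1}{k-1}$ nonnegative $k$-sets. If $k\ge 8$ and equality holds, then these sets form a classical family.
\end{thm}

We do not settle the finitely many pairs with $8\le k<10^5$ and $4k<n<5k$.

Besides the notions of \cite{HLM} and the ideas of \cite{CSS}, we use three known devices. The case distinction according to whether all sets through the largest weight are nonnegative appears in \cite{AHS}. The moment estimates in Section \ref{sec:exchange} are instances of Stein's method of exchangeable pairs \cite{Stein}. Lemma \ref{L:mixing} is a variant of the expander mixing lemma.

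\section{Preliminaries}

\begin{notation}
For $n\ge k$ we denote by $\theta(n,k)$ the smallest possible proportion of nonnegative sets among the $k$-subsets of $[n]$, taken over all weights with a nonnegative sum. For a real number $z$ we put $z_+:=\max\{z,0\}$ and $z_-:=\max\{-z,0\}$.
\end{notation}

The conjecture states that $\theta(n,k)\ge k/n$. Subtracting the mean from all weights creates no new nonnegative sets, and if all weights are zero, then every set is nonnegative. It therefore suffices to prove our theorems in the following situation, which we assume from now on.

\begin{notation}\label{N:setting}
Let $n\ge 2k\ge 4$, and let $x_1\ge\dots\ge x_n$ be weights with sum zero that are not all zero. Let $A$ be a uniformly random $k$-subset of $[n]$ and $Y:=x(A)$. Then $\EE Y=0$, and we scale the weights so that
\begin{align*}
\EE Y_+=\EE Y_-=1.
\end{align*}
We put
\begin{align*}
p:=\frac kn,\qquad \nu:=\frac{n}{n-1},\qquad \eta:=1-\frac 2n,\qquad Q:=\sum_{i=1}^nx_i^2,\qquad \mu:=\PP(Y\ge 0),
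\end{align*}
and for $i\in[n]$
\begin{align*}
y_i:=\PP(Y\ge 0\mid i\in A),\qquad a_i:=\EE[Y_+\mid i\in A],\qquad b_i:=\EE[Y_-\mid i\in A].
\end{align*}
Finally, $\eps:=1-y_1$ and $\delta:=\PP(Y\ge 0\mid 1\notin A)$.
\end{notation}

\begin{lemma}\label{L:basic}
\begin{enumerate}[\rm (a)]
\item For every function $G$ of $A$ we have $\EE[YG]=p\sum_ix_i\,\EE[G\mid i\in A]$.
\item We have $0\le a_i,b_i\le 1/p$ and $a_i-b_i=\nu(1-p)x_i$.
\item We have $y_1\ge\dots\ge y_n$, and the mean of the $y_i$ is $\mu$.
\item We have $\mu=p(1-\eps)+(1-p)\delta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Parts (a) and (d) and the inequalities in (b) follow from $\PP(i\in A)=p$. Furthermore
$a_i-b_i=\EE[Y\mid i\in A]=x_i-\frac{k-1}{n-1}x_i=\nu(1-p)x_i$.
For $i<j$, the transposition $(i\,j)$ maps the sets through $j$ bijectively to the sets through $i$ and does not decrease their weights, so $y_i\ge y_j$. Double counting gives $\sum_iy_i=n\mu$.
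\end{proof}

\begin{lemma}\label{L:degrees}
We have $p\sum_{x_i>0}x_i(y_i-\mu)_+\le 1$.
\end{lemma}
\begin{proof}
Lemma \ref{L:basic} (a), applied to the indicator of $Y\ge 0$, gives $p\sum_ix_iy_i=1$. Since $\sum_ix_i=0$ and $\sum_i(y_i-\mu)=0$, it follows that
\begin{align}\label{E:shift}
p\sum_i(x_i-x^*)(y_i-y^*)=1\qquad\text{whenever $x^*=0$ or $y^*=\mu$.}
\end{align}
If $y_i\le\mu$ for all $i$ with $x_i\le 0$, take $x^*:=0$ and $y^*:=\max\{y_i\mid x_i\le 0\}$. Otherwise take $y^*:=\mu$ and $x^*:=\min\{x_i\mid y_i>\mu\}$. In both cases $x^*\le 0$ and $y^*\le\mu$. As both sequences are non-increasing, all terms in \eqref{E:shift} are nonnegative, and a term with $x_i>0$ is at least $x_i(y_i-\mu)_+$.
\end{proof}

The Kneser graph $K(m,k)$ has the $k$-subsets of an $m$-set as its vertices, and two of them are adjacent, or \emph{opposite}, if they are disjoint. Its spectrum is well known, see \cite{GM}.

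\begin{result}\label{R:Kneser}
Let $m\ge 2k$. After division by the valency, the eigenvalues of $K(m,k)$ on the functions of mean zero are
\begin{align*}
(-1)^j\,\frac{k(k-1)\cdots(k-j+1)}{(m-k)(m-k-1)\cdots(m-k-j+1)},\qquad j=1,\dots,k.
\end{align*}
In particular, they lie in $[-t,t^2]$, where $t=k/(m-k)$. For $m>2k$, the eigenspace for the smallest eigenvalue consists of the functions $S\mapsto\sum_{i\in S}z_i$ with $\sum_iz_i=0$.
\end{result}

\section{Antidesigns}\label{sec:antidesigns}

In view of Result \ref{R:Kneser}, the notion of an antidesign from \cite{HLM} takes the following form for sets.

\begin{de}
A real function $v$ on the $k$-subsets of $[n]$ is an \emph{antidesign} if $\sum_Sv(S)z(S)=0$ for all real numbers $z_1,\dots,z_n$ with sum zero.
\end{de}

\begin{prop}\label{P:criterion}
A function $v$ is an antidesign if and only if its degree $\sum_{S\ni i}v(S)$ does not depend on the element $i$.
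\end{prop}
\begin{proof}
This follows from $\sum_Sv(S)z(S)=\sum_iz_i\sum_{S\ni i}v(S)$.
\end{proof}

\subsection{Partition based antidesigns}

If $k$ divides $n$, then the characteristic function of a partition of $[n]$ into $k$-sets is an antidesign. This gives the following known case of the conjecture \cite{BM,MS}.

\begin{cor}\label{C:divisible}
If $k$ divides $n$ and $n>2k$, then $\mu\ge p$, with equality only if the nonnegative $k$-sets form a classical family.
\end{cor}
\begin{proof}
Every partition has a nonnegative member, and a uniformly random partition has $\mu/p$ nonnegative members on average. Hence $\mu\ge p$. If equality holds, then every partition has exactly one nonnegative member, so no two nonnegative $k$-sets are disjoint. The Erd\H{o}s-Ko-Rado theorem shows that they form a classical family.
\end{proof}

\subsection{Set based antidesigns}

These correspond to the subspace based antidesigns of \cite[Section 3.4]{HLM}.

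\begin{notation}
For $k$-sets $S$ and $T$ we put
\begin{align*}
v_S(T):=\begin{cases}
\binom{n-k-1}{k-1} & \text{if $T=S$,}\\
1 & \text{if $T\cap S=\emptyset$,}\\
0 & \text{otherwise.}
\end{cases}
\end{align*}
\end{notation}

Every element has degree $\binom{n-k-1}{k-1}$, so $v_S$ is an antidesign.

\begin{cor}\label{C:opposite}
If $S$ is a negative $k$-set, then the proportion of nonnegative sets among the $k$-sets opposite to $S$ is at least $\theta(n-k,k)$.
\end{cor}
\begin{proof}
Since $v_S$ is an antidesign, the sets opposite to $S$ have positive total weight. Equivalently, the $n-k$ weights outside $S$ have a positive sum. Now apply the definition of $\theta(n-k,k)$.
\end{proof}

\subsection{Exchange based antidesigns}\label{sec:exchange}

Two $k$-sets are \emph{neighbours} if they share exactly $k-1$ elements.

\begin{notation}
For a $k$-set $S$, let $u_S$ be the function that has the value $n-k(n-k)$ on $S$, the value $1$ on the neighbours of $S$, and the value $0$ elsewhere.
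\end{notation}

Every element has degree $k$, so $u_S$ is an antidesign. We use it to bound third moments.

\begin{lemma}\label{L:third}
We have
\begin{align*}
\eta\,\EE Y_+^3\le p\sum_ix_i^2\bigl(1+(1-2p)a_i\bigr)\quad\text{and}\quad
\eta\,\EE Y_-^3\le p\sum_ix_i^2\bigl(1+(1-2p)b_i\bigr).
\end{align*}
\end{lemma}
\begin{proof}
Let $A'$ be a uniformly random neighbour of $A$ and $Y':=x(A')$. The pairs $(Y,Y')$ and $(Y',Y)$ have the same distribution. Since $u_A$ is an antidesign, we have $\EE[Y-Y'\mid A]=\frac{n}{k(n-k)}Y$. Therefore
\begin{align*}
\frac{2n}{k(n-k)}\EE Y_+^3
&=\EE\bigl[(Y-Y')\bigl(Y_+^2-(Y'_+)^2\bigr)\bigr]\\
&\le\EE\bigl[(Y-Y')^2(Y_++Y'_+)\bigr]=2\,\EE\bigl[Y_+(Y-Y')^2\bigr].
\end{align*}
Moreover, the weights outside $A$ have sum $-Y$, so
\begin{align*}
k(n-k)\,\EE\bigl[(Y-Y')^2\mid A\bigr]=\sum_{i\in A,\;j\notin A}(x_i-x_j)^2=kQ+(n-2k)\sum_{i\in A}x_i^2+2Y^2.
\end{align*}
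Together with $\EE Y_+=1$ this gives $(n-2)\EE Y_+^3\le kQ+(n-2k)p\sum_ix_i^2a_i$, which is the first inequality. The second one follows by changing the signs of all weights.
\end{proof}

\begin{cor}\label{C:variance}
We have $\displaystyle\sqrt Q\le\frac{2}{p\nu\sqrt{(1-p)\eta}}$.
\end{cor}
\begin{proof}
The Cauchy-Schwarz inequality gives $(\EE Y_\pm^2)^2\le\EE Y_\pm\cdot\EE Y_\pm^3=\EE Y_\pm^3$. By Lemma \ref{L:third} and $a_i,b_i\le 1/p$, this is at most $(1-p)Q/\eta$. Hence $\EE Y^2\le 2\sqrt{(1-p)Q/\eta}$. On the other hand, Lemma \ref{L:basic} shows that $\EE Y^2=p\nu(1-p)Q$.
\end{proof}

We also need exchanges that involve a prescribed element.

\begin{lemma}\label{L:exchange}
\begin{enumerate}[\rm (a)]
\item For every $i$ we have $a_i\le\nu\bigl(1+(1-p)x_iy_i\bigr)$.
\item If $x_i<0$, then $a_i\ge\nu\bigl(1-\frac1k+x_i\mu\bigr)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $\bar a_i:=\EE[Y_+\mid i\notin A]$, so that $pa_i+(1-p)\bar a_i=1$. Let $I$ be the indicator of $Y\ge 0$.

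(a) Condition on $i\in A$, and replace $i$ by a uniformly random element outside $A$. The resulting set $A'$ is uniformly distributed on the $k$-sets that avoid $i$, and $\EE[x(A')\mid A]=(1-\frac1{n-k})Y-x_i$. Since $x(A')_+\ge x(A')I$, we obtain $\bar a_i\ge(1-\frac1{n-k})a_i-x_iy_i$. Hence $1\ge(1-\frac1n)a_i-(1-p)x_iy_i$.

(b) Condition on $i\notin A$, and replace a uniformly random element of $A$ by $i$. The resulting set $A'$ is uniformly distributed on the $k$-sets through $i$, and $\EE[x(A')\mid A]=(1-\frac1k)Y+x_i$. As before, $a_i\ge(1-\frac1k)\bar a_i+x_i\PP(Y\ge 0\mid i\notin A)$. We multiply by $1-p$ and use $x_i<0$ to find
\begin{align*}
(1-p)a_i\ge\Bigl(1-\frac1k\Bigr)(1-pa_i)+x_i\mu .
\end{align*}
This is the assertion, since $1-p+p(1-\frac1k)=1-\frac1n$.
\end{proof}

\section{Classifying the smallest families of nonnegative sets}\label{sec:classification}

\begin{notation}
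An element is \emph{heavy} if all $k$-sets through it are nonnegative, and \emph{light} otherwise.
\end{notation}

The element $1$ is heavy if and only if $\eps=0$. In this case $\mu\ge p$, with equality only if the nonnegative $k$-sets form a classical family. We shall prove bounds of the form $\theta(n,k)\ge\kappa k/n$ for $n>Nk$, successively for $N=2,3,4$, and each bound is used in the proof of the next one. The numerical conditions involved are collected in the following notation.

\begin{notation}\label{N:parameters}
A \emph{parameter set} consists of an integer $N\ge 2$ and real numbers $\kappa,\eps_0,U,\Lambda>0$ and $R\ge 0$ with $\kappa\le 1$, $\eps_0\le 0.7$ and $\kappa/N\le 1-\eps_0$. We put
\begin{align*}
p_0:=\frac1N,\qquad s:=\frac{N-2}{N-1},\qquad \pi_0:=\max\Bigl\{p_0,\frac{\kappa}{N-1}\Bigr\},\qquad f(t):=2U(1-t)-\Lambda t,
\end{align*}
and
\begin{align*}
D_1&:=f(p_0)-1,\\
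D_2&:=f(\pi_0)-1+s\Bigl(1-\frac{p_0}{\pi_0}\Bigr),\\
D_3&:=f(1-\eps_0)-2p_0+2\sqrt{Rs\,\eps_0(1-\eps_0-\kappa p_0)},\\
D_4&:=\Bigl(1-\frac2n\Bigr)\frac{\Lambda}{\kappa}-U^2-R-\frac{2U+\Lambda}{\sqrt{n-k}}.
\end{align*}
If $N\ge 3$ and $\kappa+\eps_0\ge 1$, and if a further number $\kappa'>0$ is given, then we put $\tau:=\frac1{N-1}$, $d_0:=\kappa-1+\eps_0$ and
\begin{align*}
D_5:=\Bigl(1-\frac1{n-k}\Bigr)\kappa'-\Bigl(1+\frac{\tau(1-\tau)}2\Bigr)d_0-\frac{1+\tau}2\sqrt{\frac{1-\eps_0}{\eps_0}\,\tau d_0(1-\tau d_0)}.
\end{align*}
\end{notation}

Our first step is to bound the proportion of negative sets through the element $1$.

\begin{prop}\label{P:moments}
Consider a parameter set with $D_1,D_2,D_3\ge 0$ and $D_4>0$. If $n\ge Nk$ and $\mu\le\kappa p$, then $\eps<\eps_0$.
\end{prop}
\begin{proof}
Assume that $\eps\ge\eps_0$. We have $p\le p_0\le\frac12$ and $\frac{1-2p}{1-p}\ge s$. Indices with $x_i=0$ contribute to none of the sums below and are omitted. For the other indices we define $w_i$ and $\pi_i$ by
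\begin{align*}
w_i:=p\nu(1-p)x_i^2,\qquad a_i=\nu\bigl(1+(1-p)x_i\pi_i\bigr).
\end{align*}
Lemma \ref{L:basic} and $\sum_ix_i=0$ show that $b_i=\nu\bigl(1-(1-p)x_i(1-\pi_i)\bigr)$ and
\begin{align*}
\EE Y^2=\sum_iw_i,\qquad \EE Y_+^2=p\sum_ix_i(a_i-\nu)=\sum_iw_i\pi_i,\qquad \EE Y_-^2=\sum_iw_i(1-\pi_i).
\end{align*}

We first derive three inequalities for these sums. The Cauchy-Schwarz inequality gives $1=(\EE Y_+)^2\le\mu\,\EE Y_+^2$, so
\begin{align}\label{E:one}
\sum_iw_i\pi_i\ge\frac1{\kappa p}.
\end{align}
Next, Lemma \ref{L:third} and $1+(1-2p)\nu\le 2\nu(1-p)$ give
\begin{align*}
\eta\,(\EE Y_-^2)^2\le\eta\,\EE Y_-^3\le\sum_iw_i\bigl(2-(1-2p)x_i(1-\pi_i)\bigr).
\end{align*}
Since $2U\,\EE Y_-^2\le p\eta\,(\EE Y_-^2)^2+U^2/(p\eta)$, it follows that
\begin{align}\label{E:two}
\sum_iw_i\bigl(2U(1-\pi_i)-2p+p(1-2p)x_i(1-\pi_i)\bigr)\le\frac{U^2}{p\eta}.
\end{align}
For $x_i>0$, Lemma \ref{L:exchange} (a) says that $\pi_i\le y_i$. Hence Lemma \ref{L:degrees} gives
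\begin{align}\label{E:three}
\sum_{x_i>0}w_i\,\frac{(\pi_i-\mu)_+}{(1-p)x_i}\le\nu\le\frac1\eta .
\end{align}
We put
\begin{align*}
\Phi_i:=f(\pi_i)-2p+p(1-2p)x_i(1-\pi_i)+
\begin{cases}
\dfrac{R(\pi_i-\mu)_+}{p(1-p)x_i} & \text{if $x_i>0$,}\\[2ex]
0 & \text{if $x_i<0$.}
\end{cases}
\end{align*}
Then \eqref{E:one}, \eqref{E:two} and \eqref{E:three} combine to
\begin{align}\label{E:upper}
\sum_iw_i\Phi_i\le\frac{U^2+R}{p\eta}-\frac{\Lambda}{\kappa p}.
\end{align}
We now bound each $\Phi_i$ from below. Note that $f$ is decreasing, so $D_1\ge 0$ implies $f(t)\ge 1$ for all $t\le p_0$.

\medskip
\textbf{Case 1.} $x_i>0$.

Here $\pi_i\le y_i\le y_1\le 1-\eps_0$. The inequality between the arithmetic and the geometric mean and $\mu\le\kappa p_0$ show that
\begin{align*}
\Phi_i\ge f(\pi_i)-2p_0+2\sqrt{Rs(1-\pi_i)(\pi_i-\kappa p_0)_+}.
\end{align*}
For $\pi_i\le\kappa p_0$ the right-hand side is at least $1-2p_0\ge 0$. On the interval $[\kappa p_0,1-\eps_0]$ it is a concave function of $\pi_i$, and its value at the right endpoint is $D_3\ge 0$. Hence $\Phi_i\ge 0$.

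\medskip
\textbf{Case 2.} $x_i<0$.

Put $z:=-x_i$. From $b_i\le 1/p$, from $a_i\ge 0$ and from Lemma \ref{L:exchange} (b) we obtain, in this order,
\begin{align}\label{E:negative}
pz(1-\pi_i)\le 1,\qquad (1-p)z\pi_i\le 1,\qquad \pi_i\le\frac{\mu}{1-p}+\frac1{(1-p)kz}\le\pi_0+\frac1{(1-p)kz}.
\end{align}
If $\pi_i\le p_0$, then the first inequality gives $\Phi_i\ge f(\pi_i)-1\ge 0$.

Suppose that $\pi_i>p_0$ and put $t:=\min\{\pi_i,\pi_0\}$, so that $p_0\le t\le\pi_0\le 1$. The second inequality in \eqref{E:negative} gives $z\le\frac1{(1-p)t}$, and thus
\begin{align*}
2p+p(1-2p)z(1-\pi_i)&\le 2p+\frac{p(1-2p)(1-t)}{(1-p)t}\\
&=1-\frac{1-2p}{1-p}\Bigl(1-\frac pt\Bigr)\le 1-s\Bigl(1-\frac{p_0}t\Bigr).
\end{align*}
The function $f(t)-1+s(1-p_0/t)$ is concave on $[p_0,\pi_0]$, and its values at the endpoints are $D_1$ and $D_2$. It is therefore nonnegative on this interval, and so $\Phi_i\ge f(\pi_i)-f(t)=-(2U+\Lambda)(\pi_i-t)$. By the third inequality in \eqref{E:negative} we have
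\begin{align*}
\Phi_i\ge-\frac{2U+\Lambda}{(1-p)kz},
\end{align*}
and this bound holds throughout Case 2.

\medskip
The absolute values of the negative weights have sum $\frac12\sum_i|x_i|\le\frac12\sqrt{nQ}$. The two cases and Corollary \ref{C:variance} therefore yield
\begin{align*}
\sum_iw_i\Phi_i\ge-\frac{\nu(2U+\Lambda)}{n}\cdot\frac{\sqrt{nQ}}2\ge-\frac{2U+\Lambda}{p\sqrt{(n-k)\eta}}.
\end{align*}
We compare this with \eqref{E:upper} and multiply by $p\eta$. As $\eta\le 1$, we find $D_4\le 0$, a contradiction.
\end{proof}

Our second step concerns the case that the element $1$ is light. The important point in the next lemma is that a negative set through the element $1$ remains negative when this element is exchanged for any other one. Without this observation the factor $t(1+t)/2$ would be $t$, which is too large for our purpose.

\begin{lemma}\label{L:mixing}
Let $n\ge 2k+1$ and $t:=k/(n-k-1)$. Then
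\begin{align*}
\eps\,\theta(n-k,k)\le\Bigl(1+\frac{t(1-t)}2\Bigr)\eps\delta+\frac{t(1+t)}2\sqrt{\eps(1-\eps)\delta(1-\delta)}.
\end{align*}
\end{lemma}
\begin{proof}
We work with functions on the $k$-subsets of $X:=\{2,\dots,n\}$ and use the inner product given by the uniform probability measure. Let $K$ be the adjacency operator of the Kneser graph on $X$, divided by its valency. Let $g$ be the characteristic function of the nonnegative $k$-subsets of $X$. It has mean $\delta$ and variance $\delta(1-\delta)$.

Call a $(k-1)$-subset $B$ of $X$ \emph{bad} if $B\cup\{1\}$ is negative. The proportion of bad sets is $\eps$. For a $k$-subset $S$ of $X$, let $h(S)$ be the proportion of bad sets among the $(k-1)$-subsets of $S$. Then $0\le h\le 1$ and $h$ has mean $\eps$, so its variance is at most $\eps(1-\eps)$. Since $x_1$ is the largest weight, every $k$-set that contains a bad set is negative. Hence $\langle h,g\rangle=0$.

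Choose at random a $k$-subset $S$ of $X$, a $(k-1)$-subset $B$ of $S$ and a $k$-subset $T$ of $X\setminus S$. Then $\langle h,Kg\rangle$ is the probability that $B$ is bad and $T$ is nonnegative. Given $B$, the set $T$ is uniformly distributed on the $k$-sets opposite to $B\cup\{1\}$. Thus Corollary \ref{C:opposite} gives
\begin{align*}
\langle h,Kg\rangle\ge\eps\,\theta(n-k,k).
\end{align*}
Put $h_0:=h-\eps$, $g_0:=g-\delta$ and $c:=t(1-t)/2$. Then $\langle h_0,g_0\rangle=-\eps\delta$, so
\begin{align*}
\langle h,Kg\rangle=\eps\delta+\langle h_0,Kg_0\rangle=(1+c)\eps\delta+\langle h_0,(K+c)g_0\rangle .
\end{align*}
By Result \ref{R:Kneser}, the operator $K+c$ has norm at most $t(1+t)/2$ on the functions of mean zero. The Cauchy-Schwarz inequality completes the proof.
\end{proof}

\begin{prop}\label{P:step}
Consider a parameter set with $D_1,D_2,D_3\ge 0$ and $D_4>0$, and let $n\ge Nk+1$. Suppose that one of the following conditions holds.
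\begin{enumerate}[\rm (i)]
\item $\kappa+\eps_0\le 1$.
\item $N\ge 3$, $\kappa+\eps_0\ge 1$, $\theta(n-k,k)\ge\kappa'k/(n-k)$ and $D_5>0$.
\end{enumerate}
Then $\theta(n,k)\ge\kappa k/n$. Moreover, if $\mu\le\kappa p$, then the element $1$ is heavy.
\end{prop}
\begin{proof}
It suffices to prove the last statement, since a heavy element gives $\mu\ge p\ge\kappa p$. So let $\mu\le\kappa p$ and put $d:=\kappa-1+\eps$. Proposition \ref{P:moments} gives $\eps<\eps_0$, and Lemma \ref{L:basic} (d) gives
\begin{align*}
0\le\delta\le\frac{k}{n-k}\,d .
\end{align*}
Under condition (i) we have $d<0$, so this situation does not occur.

Suppose that (ii) holds and assume that $\eps>0$. With $t=k/(n-k-1)$ we have $t\le\tau\le\frac12$ and $\delta\le td\le\frac12$. Dividing the inequality of Lemma \ref{L:mixing} by $\eps t$, we obtain
\begin{align*}
\Bigl(1-\frac1{n-k}\Bigr)\kappa'\le\Bigl(1+\frac{t(1-t)}2\Bigr)d+\frac{1+t}2\sqrt{\frac{1-\eps}{\eps}\,td(1-td)}.
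\end{align*}
The right-hand side increases with $t$ on $[0,\frac12]$, so we may replace $t$ by $\tau$.

We claim that it is then a non-decreasing function of $\eps$ on $(1-\kappa,\,0.7]$. The first summand has slope at least $1$. Let $H$ be the second summand. As $d\le\eps\le 0.7$, we have $H\le\frac34\sqrt{(1-\eps)/2}\le 1-\eps$. Since $d/\eps$ is non-decreasing and $\tau(1-\eps)\le 1-\tau d$, we also have
\begin{align*}
\frac{H'}{H}\ge-\frac1{2(1-\eps)}-\frac{\tau}{2(1-\tau d)}\ge-\frac1{1-\eps}.
\end{align*}
Hence $H'\ge-1$, which proves the claim. We may therefore replace $\eps$ by $\eps_0$. This gives $D_5\le 0$, a contradiction.
\end{proof}

It remains to choose the parameters. In the table below, and in the table of Section \ref{sec:small}, the number $\kappa'$ of a row is the number $\kappa$ of the preceding row. The entries in the columns $D_1,\dots,D_5$ are the values of the expressions in Notation \ref{N:parameters}, rounded down, and an entry $0$ is exact. As $D_4$ and $D_5$ increase with $n$ and with $n-k$, it suffices to evaluate them for the smallest admissible $k$ and $n=Nk+1$.

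\begin{center}\small
\begin{tabular}{llllll@{\qquad}lllll}
\multicolumn{11}{c}{Parameters for $k\ge 10^5$}\\
\toprule
$N$ & $\kappa$ & $\eps_0$ & $U$ & $\Lambda$ & $R$ & $D_1$ & $D_2$ & $D_3$ & $D_4$ & $D_5$\\
\midrule
2 & 0.4975 & 0.5 & 2 & 2 & 0 & 0 & 0 & 0 & 0.0010 & --\\
3 & 0.758 & 0.459 & 1.17 & 1.345 & 0.39 & 0.111 & 0.0036 & 0.0010 & 0.0072 & 0.0001\\
4 & 1 & 0.443 & 0.91 & 1.13 & 0.29 & 0.082 & 0.0033 & 0.0011 & 0.0065 & 0.0005\\
\bottomrule
\end{tabular}
\end{center}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $k\ge 10^5$. The first row satisfies condition (i) of Proposition \ref{P:step}, so $\theta(n,k)\ge 0.4975\,k/n$ for all $n\ge 2k+1$. Consequently the second row satisfies condition (ii) for all $n\ge 3k+1$, and we obtain $\theta(n,k)\ge 0.758\,k/n$ in this range. This in turn shows that the third row satisfies condition (ii) for all $n\ge 4k+1$. For these $n$ we conclude that $\mu\ge p$, and that the element $1$ is heavy if $\mu=p$. In the latter case the nonnegative $k$-sets are precisely the sets through $1$. The remaining value $n=4k$ is covered by Corollary \ref{C:divisible}.
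\end{proof}

Since Theorem \ref{thm:main} holds for all large $k$, it has a counterpart for independent random variables with no exceptions.

\begin{cor}
Let $\xi_1,\dots,\xi_m$ be independent Bernoulli variables with success probability $q$, where $0<q\le\frac14$. For all real numbers $c_1,\dots,c_m$ we have
\begin{align*}
\PP\Bigl(\sum_ic_i\xi_i\ge q\sum_ic_i\Bigr)\ge q.
\end{align*}
\end{cor}
\begin{proof}
Extend $c_1,\dots,c_m$ by zeros to $n$ numbers, subtract their mean, and put $k:=\lfloor qn\rfloor$. For large $n$, Theorem \ref{thm:main} shows that $\sum_{i\in A\cap[m]}c_i\ge\frac kn\sum_ic_i$ holds with probability at least $k/n$. As $n$ tends to infinity, the distribution of $A\cap[m]$ tends to that of $\{i\mid\xi_i=1\}$. There are only finitely many subsets of $[m]$, and a subset that violates the limiting inequality violates the inequality for all large $n$. The assertion follows.
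\end{proof}

\section{The case of small $k$}\label{sec:small}

For small $k$ the last term of $D_4$ is no longer negligible, and we compensate for it by one more application of Proposition \ref{P:step}. For the first seven values of $k$ we rely on the following computer-assisted result.

\begin{result}[\cite{HS}]\label{R:HS}
If $k\le 7$ and $n\ge 4k$, then $\theta(n,k)\ge k/n$.
\end{result}

\begin{center}\small
\begin{tabular}{llllll@{\qquad}lllll}
\multicolumn{11}{c}{Parameters for $k\ge 8$}\\
\toprule
$N$ & $\kappa$ & $\eps_0$ & $U$ & $\Lambda$ & $R$ & $D_1$ & $D_2$ & $D_3$ & $D_4$ & $D_5$\\
\midrule
2 & 0.29 & 0.5 & 2 & 2 & 0 & 0 & 0 & 0 & 0.085 & --\\
3 & 0.58 & 0.52 & 1.25 & 2 & 0.4 & 0 & 0 & 0.018 & 0.118 & 0.003\\
4 & 0.8 & 0.52 & 1 & 1.9 & 0.4 & 0.025 & 0.0016 & 0.022 & 0.051 & 0.003\\
5 & 1 & 0.52 & 0.9 & 2 & 0.42 & 0.04 & 0 & 0.004 & 0.010 & 0.005\\
\bottomrule
\end{tabular}
\end{center}

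\begin{proof}[Proof of Theorem \ref{thm:five}]
By Result \ref{R:HS} we may assume that $k\ge 8$. We apply Proposition \ref{P:step} to the rows of the table in turn, with condition (i) for the first row and condition (ii) for the others. Each row gives $\theta(n,k)\ge\kappa k/n$ for all $n\ge Nk+1$, which is the hypothesis needed for the next row. The last row shows for $n\ge 5k+1$ that $\mu\ge p$, and that equality forces the element $1$ to be heavy and hence the family to be classical. For $n=5k$ we use Corollary \ref{C:divisible}.
\end{proof}

\begin{remark}
Theorems \ref{thm:main} and \ref{thm:five}, Corollary \ref{C:divisible} and Result \ref{R:HS} leave only the pairs with $8\le k<10^5$ and $4k<n<5k$. For these pairs the third row of the last table still guarantees at least $\frac45\binom{n-1}{k-1}$ nonnegative $k$-sets.
\end{remark}

\end{document}
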